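\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ee}{\varepsilon}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\dur}{\operatorname{dur}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Szlenk index and copies of $C(K)$]{Szlenk index and copies of $C(K)$:\\ sharp bounds for operators and projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain proved that an operator on a $C(K)$ space whose Szlenk index exceeds $\omega^\alpha$ fixes a copy of $C[0,\omega^{\omega\alpha}]$. We show that the exponential loss in this theorem is necessary for every countable ordinal $\alpha\ge 1$, even for positive surjections. We then determine the largest $C(K)$ space which embeds into every complemented subspace of $C[0,1]$ of a given countable Szlenk index. Projections do exactly one step better than surjections unless $\alpha$ is a power of $\omega$. In particular, Szlenk index $\omega^{\alpha+1}$ forces a complemented subspace of $C[0,1]$ to contain $C[0,\omega^{\omega^\alpha}]$ if and only if $\alpha$ is $1$, $2$, an epsilon number, or the successor of an epsilon number.
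\end{abstract}

\thanks{2020 \textit{Mathematics Subject Classification}. Primary: 46B03, 46E15; Secondary: 47B38.}
\thanks{\textit{Key words}: Szlenk index, spaces of continuous functions, complemented subspaces, ordinal ranks.}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Bessaga and Pe\l czy\'nski \cite{BP}, the spaces
$$C_\alpha:=C[0,\omega^{\omega^\alpha}],\qquad \alpha<\omega_1,$$
represent all isomorphism classes of $C(K)$ with $K$ compact and countably infinite. The Szlenk index tells them apart, since $Sz(C_\alpha)=\omega^{\alpha+1}$ \cite{S}. It is then natural to ask whether an operator on a $C(K)$ space can have Szlenk index $\omega^{\alpha+1}$ without fixing a copy of $C_\alpha$, that is, without being an isomorphism on a subspace isomorphic to $C_\alpha$. Alspach showed that it cannot when $\alpha=1$ \cite{A1}, and that it can when $\alpha=2$ \cite{A2}. The general positive result is due to Bourgain \cite{B}; see also \cite[Theorem 2.3]{KL}:
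\begin{quote}
\emph{If $1\le\alpha<\omega_1$ and $T:C(K)\to Y$ has $Sz(T)>\omega^\alpha$, then $T$ fixes a copy of $C[0,\omega^{\omega\alpha}]$.}
\end{quote}
In the other direction, extending an example of Gasparis, Alspach \cite{A3} constructed a surjection of $C_\alpha$ onto itself fixing no copy of $C_\alpha$ whenever $\alpha$ is not a power of $\omega$. For most ordinals these two results are very far apart. When $\alpha=\omega$, for example, Bourgain's theorem gives only $C_2$, while the examples do not even exclude $C_\omega$.

The same question for projections is a basic part of the study of complemented subspaces of $C[0,1]$, for which we refer to Rosenthal's survey \cite{R2}. If $X$ is such a subspace and $Sz(X)=\omega^{\alpha+1}$, then $C_\alpha$ is a quotient of $X$ \cite{AB}, $X$ is a quotient of $C_\alpha$ \cite{Ben}, and $X$ contains the Schreier space of order $\alpha$ \cite{G}. Must $X$ contain $C_\alpha$? To our knowledge, the answer was known only where Bourgain's theorem supplies it.

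We settle both questions for every ordinal. For $1\le\alpha<\omega_1$, let
$$\bb(\alpha)=1+\max\{\beta:\omega^\beta\le\alpha\},\qquad \cc(\alpha)=1+\min\{\beta:\alpha\le\omega^\beta\}.$$
Thus $\cc(\alpha)=\bb(\alpha)$ if $\alpha$ is a power of $\omega$, and $\cc(\alpha)=\bb(\alpha)+1$ otherwise. The space in Bourgain's theorem is isomorphic to $C_{\bb(\alpha)}$. Since a surjection of $C_\alpha$ onto itself has Szlenk index $\omega^{\alpha+1}$, our first result says that his theorem cannot be improved for any $\alpha$.

\begin{theorem}\label{A}
For each $1\le\alpha<\omega_1$ there is a positive, unital surjection $Q:C_\alpha\to C_\alpha$ which fixes no copy of $C_{\bb(\alpha)+1}$.
\end{theorem}

For projections, Bourgain's theorem can be improved, and we find the exact bound.

\begin{theorem}\label{B}
Let $1\le\alpha<\omega_1$.
\begin{enumerate}[(i)]
\item Every complemented subspace $X$ of $C[0,1]$ with $Sz(X)>\omega^\alpha$ contains a copy of $C_{\cc(\alpha)}$.
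\item There is a complemented subspace $X$ of $C_\alpha$ which has $C_\alpha$ as a quotient, so that $Sz(X)=\omega^{\alpha+1}$, and which contains no copy of $C_{\cc(\alpha)+1}$.
\end{enumerate}
\end{theorem}

Recall that $\alpha$ is an \emph{epsilon number} if $\omega^\alpha=\alpha$.

\begin{corollary}\label{C}
Let $1\le\alpha<\omega_1$. Every surjection of $C_\alpha$ onto itself fixes a copy of $C_\alpha$ if and only if $\alpha$ is $1$ or an epsilon number. Furthermore, the following are equivalent.
\begin{enumerate}[(i)]
\item Every complemented subspace of $C[0,1]$ with Szlenk index $\omega^{\alpha+1}$ contains a copy of $C_\alpha$.
\item Every complemented subspace of $C_\alpha$ with Szlenk index $\omega^{\alpha+1}$ is isomorphic to $C_\alpha$.
\item $\alpha$ is $1$, $2$, an epsilon number, or the successor of an epsilon number.
\end{enumerate}
\end{corollary}

For all other $\alpha$, starting with $\alpha=3$, the space in Theorem \ref{B}(ii) has the Szlenk index of $C_\alpha$ without containing it, and so is not isomorphic to any $C(K)$ space.

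We indicate the methods and their origins. Alspach's examples may be viewed as randomly deleting the pieces of one fixed height from a tree. We delete pieces of all heights at once, with summable rates, and compute exactly what survives. To estimate the resulting operators we test them on averages over successive levels of a weakly null tree, with a gliding hump in the case of $c_0$-sums. These techniques are used for the Szlenk index by Causey \cite{C}. The deletion operators form a resolvent family, and the space in Theorem \ref{B}(ii) is an associated real interpolation space. That such spaces are retracts of vector-valued sequence spaces is classical; see \cite{T}.

The proof of Theorem \ref{B}(i) uses a variant of the Wolfe index \cite{W,A2,A3} and a form of Bourgain's combinatorial argument \cite{B}, both of which we prove in the form needed. The new ingredient is Lemma \ref{square}, where the identity $P=P^2$ is used to square a bound on the mass that can pass through many levels of a tree.

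\section{Combinatorial preliminaries}

All Banach spaces are real. For a weak$^*$-compact set $W$ and $\ee>0$, $s_\ee(W)$ is the set of points of $W$ all of whose relative weak$^*$-neighborhoods have diameter greater than $\ee$. We iterate $s_\ee$, taking intersections at limit ordinals, and let $Sz(W)=\sup_{\ee>0}\min\{\xi:s_\ee^\xi(W)=\varnothing\}$, where $\min\varnothing=\infty$. As usual, $Sz(T)=Sz(T^*B_{Y^*})$ for an operator $T$ into $Y$, and $Sz(X)=Sz(B_{X^*})$. We use from \cite{BP} that $C[0,\omega^\xi]$ is isomorphic to $C_\alpha$ when $\omega^\alpha\le\xi<\omega^{\alpha+1}$, and that $C_\alpha$ is isomorphic to its hyperplanes and to $c_0(C_\alpha)$.

\subsection{Trees}
A \emph{tree} is a set of finite sequences closed under initial segments. In a well-founded tree, the \emph{rank} of a node is the least ordinal greater than the ranks of its immediate successors, and the rank of the tree is that of $\varnothing$. An ordinal-valued function which strictly decreases under extension dominates the rank.

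For $1\le\xi<\omega_1$, let $\Gamma_\xi$ consist of the non-empty sequences $s=((\rho_1,n_1),\ldots,(\rho_k,n_k))$ with $\xi>\rho_1>\ldots>\rho_k$ and $n_i\in\nn$. We call $\rho(s)=\rho_k$ the \emph{label} of $s$ and put $\rho(\varnothing)=\xi$. We write $\preceq$ for the initial segment order and $s^-$ for the immediate predecessor of $s$, which may be $\varnothing$. We identify $\Gamma_\xi$ with $\nn$ through an enumeration in which every node comes after its predecessors. The symbol $<$ between nodes refers to this enumeration.

Let $K_\xi\subset\{0,1\}^\nn$ be the set of all $\preceq$-chains in $\Gamma_\xi$, including the empty chain. All chains are finite, and $K_\xi$ is compact. Let $[s]=\{t\in\Gamma_\xi:t\preceq s\}$, and let $L_\xi$ be the closed subset of $K_\xi$ consisting of $\varnothing$ and the chains $[s]$. In either space, the $\eta$th derived set, for $\eta\le\xi$, consists of $\varnothing$ and those $S$ with $\rho(\max S)\ge\eta$. So both spaces are homeomorphic to $[0,\omega^\xi]$ by the Mazurkiewicz--Sierpi\'nski theorem.

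The functions $e_s(S)=1_S(s)$ span a dense subspace of $C_0(L_\xi)=\{f\in C(L_\xi):f(\varnothing)=0\}$, and
$$\Bigl\|\sum_t a_te_t\Bigr\|=\max_s\Bigl|\sum_{t\preceq s}a_t\Bigr|.$$
For $\eta<\rho(s)$, the sequence $(e_{s\smallfrown(\eta,n)})_{n=1}^\infty$ is disjointly supported, hence weakly null. If $u_1\prec\ldots\prec u_k$, then the differences $e_{u_i}-e_{u_{i+1}}$ are indicators of disjoint sets, and every average of the $e_{u_i}$ has norm $1$.

\subsection{Units}
A \emph{$\zeta$-unit} is an interval of ordinals of the form $[\omega^\zeta q,\omega^\zeta(q+1))$. Given non-negative integers $N=(N_\zeta)_{\zeta<\alpha}$, let $\mathcal T(\alpha,N)$ be the tree of strictly decreasing sequences in $[0,\omega^\alpha)$ such that, for each $\zeta<\alpha$, at most $N_\zeta$ of the $\zeta$-units contain two or more terms.

\begin{lemma}\label{units}
The rank of $\mathcal T(\alpha,N)$ is less than $\omega^{\bb(\alpha)+1}$ and at most $\omega^{\cc(\alpha)}$.
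\end{lemma}

\begin{proof}
Increasing $\alpha$, and putting $N_\zeta=1$ for the new indices, enlarges the tree. It therefore suffices to prove the following statements for all $\beta$ and all $N$.
\begin{enumerate}
\item[$(a_\beta)$] The rank of $\mathcal T(\omega^\beta,N)$ is at most $\omega^{1+\beta}$.
\item[$(b_\beta)$] For each $n\in\nn$, the rank of $\mathcal T(\omega^\beta n,N)$ is less than $\omega^{1+\beta+1}$.
\end{enumerate}
Statement $(a_0)$ is clear. Suppose $\beta>0$ and $(b_{\beta'})$ holds for all $\beta'<\beta$. The first term of a sequence in $\mathcal T(\omega^\beta,N)$ is less than $\omega^{\omega^{\beta'}n}$ for some $\beta'<\beta$ and $n\in\nn$, and so are all later terms. Thus every one-term sequence has rank less than $\omega^{1+\beta'+1}\le\omega^{1+\beta}$, which gives $(a_\beta)$.

Now assume $(a_\beta)$ and put $\theta=\omega^\beta$. Write each $x<\omega^{\theta n}$ as
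$$x=\omega^{\theta(n-1)}d_{n-1}(x)+\ldots+\omega^\theta d_1(x)+d_0(x),\qquad d_j(x)<\omega^\theta.$$
Let $x>x'$ be consecutive terms of a sequence in $\mathcal T(\theta n,N)$, and let $j$ be the largest index with $d_j(x)\ne d_j(x')$. Then $x$ and $x'$ lie in the same $\theta(j+1)$-unit $U$, and we give this step the color $(j,U)$. At most $k=1+\sum_{j=1}^{n-1}N_{\theta j}$ colors occur in one sequence.

For each color $(j,U)$, list the digits $d_j(x')$ from the steps of that color. This list is strictly decreasing. Two of its entries lie in the same $\zeta$-unit, $\zeta<\theta$, if and only if the corresponding terms lie in the same $(\theta j+\zeta)$-unit. So the list belongs to $\mathcal T(\theta,(N_{\theta j+\zeta})_{\zeta<\theta})$, where by $(a_\beta)$ it has rank less than $\omega^{1+\beta}$.

To a non-empty sequence in which $l$ colors occur, assign the natural (Hessenberg) sum of the ranks of its $l$ lists and of $k-l$ copies of $\omega^{1+\beta}$. This ordinal strictly decreases under extension. Hence the tree has rank at most $\omega^{1+\beta}k+1$.
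\end{proof}

\subsection{Large sets}
The rest of this section is used only in Section \ref{positive}. For each countable $\gamma>0$, fix ordinals $\gamma_j<\gamma$, $j\in\nn$, with $\sup_j\omega^{\gamma_j}j=\omega^\gamma$. Every non-empty finite set $E\subset\nn$ is \emph{$0$-large}. For $\gamma>0$, $E$ is \emph{$\gamma$-large} if, for each $j\le\min E$, it contains $\min E$ successive $\gamma_j$-large subsets. By induction, a $\gamma$-large set remains $\gamma$-large if we add elements to it, or move its elements to the left while keeping their order.

Let $\mathcal G$ be a class of non-empty finite subsets of $\nn$, viewed as increasing sequences. Its \emph{duration} $\dur\mathcal G$ is the rank of the tree of all finite sets having no proper initial segment in $\mathcal G$. The \emph{concatenation} of $\mathcal G$ and $\mathcal H$ consists of the unions of a member of $\mathcal G$ and a later member of $\mathcal H$. It has duration at most $\dur\mathcal H+\dur\mathcal G$.

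The class $\mathcal G[\mathcal H]$ consists of the unions of successive members of $\mathcal H$ whose minima form a member of $\mathcal G$. It has duration at most $\dur\mathcal H\cdot\dur\mathcal G$. Indeed, cut a set greedily into members of $\mathcal H$ as it is read from left to right. Let $x$ be the rank of the set of minima so far and $y$ the rank of the current piece. Then $\dur\mathcal H\cdot x+y$ strictly decreases until a member of $\mathcal G[\mathcal H]$ has been read.

Given sets $(A_m)_{m\in E}$ and $F=\{f_1<\ldots<f_r\}\subset E$, put $f_{r+1}=\infty$ and
$$A^F=\bigcap_{i=1}^r\ \bigcup\{A_m:m\in E,\ f_i\le m<f_{i+1}\}.$$
Let $\Theta(0)=1$ and $\Theta(1+\beta)=\omega^{\omega^\beta}$.

\begin{lemma}\label{merge}
Fix $\lambda>0$. For each countable $\gamma$ and each $\tau>0$ there is a class $\mathcal G(\gamma,\tau)$ of duration at most $\Theta(\gamma)$ with the following property. If $E\in\mathcal G(\gamma,\tau)$, $\pi$ is a positive measure of mass at most $\lambda$, and $\pi(A_m)\ge u$ for all $m\in E$, then $\pi(A^F)\ge u-\tau$ for some $\gamma$-large $F\subset E$.
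\end{lemma}

\begin{proof}
Let $\mathcal G(0,\tau)$ be the class of singletons. Suppose $\gamma>0$ and the lemma holds below $\gamma$. For $m\in\nn$, put $k=m^2$ and $\tau'=\tau/2k$, and fix an integer $n>\lambda/\tau'$. Let $\mathcal D$ be the concatenation of $k$ classes, namely $m$ copies of $\mathcal G(\gamma_j,\tau')$ for each $j\le m$. Let $\mathcal D^0$ be the class of singletons and $\mathcal D^{i+1}=\mathcal D[\mathcal D^i]$. We define the members of $\mathcal G(\gamma,\tau)$ with minimum $m$ to be the members of $\mathcal D^n$ with minimum $m$. The ordinals below $\Theta(\gamma)$ are closed under sums and products, so $\dur\mathcal D^n<\Theta(\gamma)$ for each $m$. Hence $\dur\mathcal G(\gamma,\tau)\le\Theta(\gamma)$.

Take $E\in\mathcal G(\gamma,\tau)$ with minimum $m$, and write $A_U=\bigcup_{l\in U}A_l$ for $U\subset E$. The set $E$ is a union of successive parts from $\mathcal D^{n-1}$ whose minima form a member of $\mathcal D$. If some part $U$ has $\pi(A_U)<\pi(A_E)-\tau'$, pass to that part and repeat. This cannot happen $n$ times. So we reach a set $U\subset E$ with successive parts $U_1,\ldots,U_p$ whose minima form a member of $\mathcal D$, and such that $\pi(A_{U_i})\ge\pi(A_U)-\tau'$ for all $i$.

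Attach the set $A_{U_i}$ to the integer $\min U_i$, and apply the inductive hypothesis in each of the $k$ classes making up $\mathcal D$. We obtain successive sets $F_1,\ldots,F_k$, with $m$ of them $\gamma_j$-large for each $j\le m$. The $k$ associated intersections lie in $A_U$, and each has measure at least $\pi(A_U)-2\tau'$. Their common part therefore has measure at least $\pi(A_U)-2k\tau'\ge u-\tau$. Let $F$ be $F_1\cup\ldots\cup F_k$ with its least element replaced by $m$. Then $F$ is $\gamma$-large and $A^F$ contains this common part.
\end{proof}

\section{Random deletion}\label{deletion}

Fix $1\le\alpha<\omega_1$, and let $K=K_{\omega^\alpha}$ and $L=L_{\omega^\alpha}$. Both $C(K)$ and $C(L)$ are identified with $C_\alpha$ by homeomorphisms of the underlying spaces. Choose $r_\zeta>0$, $\zeta<\alpha$, with $\sum_\zeta r_\zeta\le1/2$. For each $\zeta<\alpha$, give every $\zeta$-unit in $[0,\omega^\alpha)$ the \emph{rate} $r_\zeta$.

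There are countably many such units $U$. Let $Y_U$ be an exponential random variable with the rate of $U$, and let $Y$ be exponential with rate $1$, all independent. For $t>0$, say $U$ is \emph{$t$-deleted} if $Y_U<Y/t$. For a family $\mathcal U$ of units with total rate $r$, we have
\begin{equation}\label{survive}
\mathbb P(\text{no member of $\mathcal U$ is $t$-deleted})=\mathbb E\,e^{-rY/t}=\frac{t}{t+r}.
\end{equation}
Let $\Omega_t$ be the random set of nodes of $\Gamma_{\omega^\alpha}$ whose label lies in no $t$-deleted unit, and define
$$R_tf(S)=\mathbb E f(S\cap\Omega_t),\qquad f\in C(K),\ S\in K.$$
By dominated convergence, $R_t$ is a positive, unital operator on $C(K)$.

For $A\in K$, let $\chi_A(S)=1$ if $A\subset S$ and $\chi_A(S)=0$ otherwise. These functions span a dense subalgebra of $C(K)$. By \eqref{survive},
\begin{equation}\label{diag}
R_t\chi_A=\frac{t}{t+r_A}\chi_A,
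\end{equation}
where $r_A\le|A|/2$ is the total rate of the units containing the label of some member of $A$.

\begin{proposition}\label{singular}
Let $(t_j)_{j=1}^\infty$ be positive numbers. Let $\xi=\omega^{\cc(\alpha)+1}$, or assume $(t_j)$ is bounded and let $\xi=\omega^{\bb(\alpha)+1}$. Then for every operator $V=(V_j):C_0(L_\xi)\to c_0(C(K))$,
$$\inf_{\|x\|=1}\ \sup_j\|R_{t_j}V_jx\|=0.$$
\end{proposition}

\begin{proof}
Assume $\|V\|\le1$, and fix $0<\delta<1$ and $n\in\nn$. For $t>0$, let $\mathcal W(t)$ be the tree of sequences $m_1<\ldots<m_k$ in $\nn$ for which there exist $S\in K$ and $t'\le t$ with
\begin{equation}\label{hit}
\mathbb P\bigl(S\cap\Omega_{t'}\cap(m_{i-1},m_i]\neq\varnothing\text{ for all }1\le i\le k\bigr)\ge\delta .
\end{equation}
Here $m_0=0$. We may take $S\subset[1,m_k]$, and we call such an $S$ a witness.

\emph{Step 1: the rank of $\mathcal W(t)$.} Given a witness $S$, let $x_i$ be the label of the first member of $S\cap(m_{i-1},m_i]$. Then $x_1>\ldots>x_k$. A unit containing two of the $x_i$ contains two consecutive ones, and hence all labels from one of the sets $S\cap(m_{i-1},m_i]$. So on the event in \eqref{hit}, no such unit is $t'$-deleted. By \eqref{survive}, at most $N_\zeta=\lfloor t/\delta r_\zeta\rfloor$ of these units are $\zeta$-units. Thus $(x_i)_{i=1}^k\in\mathcal T(\alpha,N)$.

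Assign to $(m_i)_{i=1}^k$ the maximum rank of $(x_i)_{i=1}^k$ over the finitely many witnesses. Witnesses restrict to witnesses for initial segments, so this function strictly decreases under extension. Hence the rank of $\mathcal W(t)$ is at most that of $\mathcal T(\alpha,N)$. By Lemma \ref{units}, under either hypothesis there is one ordinal $\xi_0<\xi$ which bounds the ranks of all the trees $\mathcal W(t_j)$.

\emph{Step 2: one block.} Suppose $q\in\nn$, $u_0\in\Gamma_\xi\cup\{\varnothing\}$, and $\rho(u_0)>\eta+\xi_0$. We find $u_0\prec u_1\prec\ldots\prec u_k$ with $\rho(u_k)\ge\eta$ such that, pointwise on $K$,
\begin{equation}\label{block}
|R_{t_j}V_je_{u_1}|\le2\delta+R_{t_j}v_j\quad(j\le q),\qquad\text{where } v_j=\sum_{i<k}|V_j(e_{u_i}-e_{u_{i+1}})|.
\end{equation}
Let $\mathcal W=\mathcal W(\max_{j\le q}t_j)$. Suppose $u_{i-1}$ has been chosen and $(m_1,\ldots,m_{i-1})\in\mathcal W$ has rank $h$. By weak nullity, choose an immediate successor $u_i$ of $u_{i-1}$, with label $\eta+h$, such that
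$$|V_je_{u_i}(S)|\le\delta/2\quad\text{for all $j\le q$ and all $S\in K$ with $S\subset[1,m_{i-1}]$}.$$
Such a label is available because the ranks $h$ are at most $\xi_0$ and strictly decrease. By uniform continuity, choose $m_i>m_{i-1}$ so that replacing $S$ by $S\cap[1,m_i]$ changes each $V_je_{u_i}(S)$, $j\le q$, by at most $\delta/2$. Then
$$|V_je_{u_i}(S)|\le\delta\quad\text{whenever }S\cap(m_{i-1},m_i]=\varnothing.$$
We stop at the first $k$ with $(m_1,\ldots,m_k)\notin\mathcal W$.

For $S\in K$ and $j\le q$, with probability greater than $1-\delta$ the set $S'=S\cap\Omega_{t_j}$ misses some interval $(m_{i-1},m_i]$. In that case $|V_je_{u_1}(S')|\le\delta+v_j(S')$. Taking expectations gives \eqref{block}.

\emph{Step 3: averaging.} Since $(\xi_0+1)n<\xi$, we can build $n$ consecutive blocks along one chain of $\Gamma_\xi$, using $\eta=(\xi_0+1)(n-l)$ for the $l$th block. We use $q=q_{l-1}$ for this block, where $q_0=1$. If $w_l$ is its first node, we then choose $q_l>q_{l-1}$ so that $\|V_je_{w_l}\|\le\delta$ for all $j>q_l$.

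Let $x=\frac1n\sum_{l=1}^ne_{w_l}$, so that $\|x\|=1$, and fix $j$. The differences appearing in all the blocks are indicators of disjoint sets. Thus the $n$ functions $v_j$ belonging to the blocks have sum at most $1$. With at most one exception, each $l$ satisfies $j\le q_{l-1}$ or $j>q_l$. We use \eqref{block} in the first case and the choice of $q_l$ in the second, and obtain $\|R_{t_j}V_jx\|\le2\delta+2/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Define $Q:C(K)\to C(L)$ by $Qf=(R_1f)|_L$. This operator is positive and unital. Let $\xi=\omega^{\bb(\alpha)+1}$, so that $C_0(L_\xi)$ is isomorphic to $C_{\bb(\alpha)+1}$. If $QV$ were bounded below for some $V:C_0(L_\xi)\to C(K)$, then so would $R_1V$ be, contrary to Proposition \ref{singular}.

It remains to see that $Q$ is onto. The probability measure $Q^*\delta_{[s]}$ is the law of $[s]\cap\Omega_1$. By \eqref{survive}, it gives mass at least $2/3$ to $\{S\in K:\max S=s\}$. Also $Q^*\delta_\varnothing=\delta_\varnothing$. These sets, together with $\{\varnothing\}$, are pairwise disjoint. Hence $\|Q^*\mu\|\ge\|\mu\|/3$ for all $\mu\in\ell_1(L)=C(L)^*$, and $Q$ is surjective.
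\end{proof}

\section{A complemented subspace}

We keep the notation of Section \ref{deletion} and put $T_j=R_{4^j}$ for $j\ge0$. These operators commute. Checking on the functions $\chi_A$ with \eqref{diag}, we find
\begin{equation}\label{res}
T_{j+1}-T_j=\tfrac34T_{j+1}(I-T_j),\qquad (I-T_k)T_j=4^{j-k}T_k(I-T_j).
\end{equation}
In particular, $\|(I-T_k)T_j\|\le2\min\{1,4^{j-k}\}$. For $f\in C(K)$, let
$$J_{-1}f=f,\qquad J_jf=2^j(I-T_j)f\quad(j\ge0),$$
and define
$$X=\{f\in C(K):\lim_j\|J_jf\|=0\},\qquad\|f\|_X=\sup_{j\ge-1}\|J_jf\|.$$
Then $J=(J_j)_{j\ge-1}$ is an isometry of $X$ into $c_0(C(K))$.

\begin{proof}[Proof of Theorem \ref{B}(ii)]
For $g=(g_j)_{j\ge-1}\in c_0(C(K))$, put
$$Gg=T_0g_{-1}+\frac34\sum_{j\ge0}2^{-j}T_{j+1}g_j.$$
Then $\|Gg\|\le\frac52\|g\|$. For $k\ge0$, the estimate following \eqref{res} gives
$$\|J_kGg\|\le3\sum_{j\ge-1}2^{-|j+1-k|}\|g_j\|.$$
The right side is at most $9\|g\|$ and tends to $0$ as $k\to\infty$. So $G$ maps $c_0(C(K))$ boundedly into $X$. For $f\in X$, the first identity in \eqref{res} gives $GJf=\lim_jT_jf=f$. Therefore $JG$ is a projection onto $J(X)$, and $X$ is isomorphic to a complemented subspace of $c_0(C(K))$, hence of $C_\alpha$.

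The operator $R_1=T_0$ maps $C(K)$ into $X$, and $Q$ is onto. So restriction to $L$ maps $X$ onto $C(L)$. Thus $C_\alpha$ is a quotient of $X$, and $Sz(X)=\omega^{\alpha+1}$.

Finally, let $f\in X$. For $j\ge0$,
$$\|J_jf-T_{j+2}J_jf\|=2^j\|(I-T_j)(I-T_{j+2})f\|\le\tfrac12\|f\|_X,$$
and also $\|J_{-1}f-T_1J_{-1}f\|\le\frac12\|f\|_X$. Consequently
$$\|f\|_X\le2\sup_{j\ge-1}\|T_{j+2}J_jf\|.$$
Let $\xi=\omega^{\cc(\alpha)+1}$. If $V:C_0(L_\xi)\to X$ were an isomorphic embedding, then $JV$ would contradict Proposition \ref{singular}. So $X$ contains no copy of $C_{\cc(\alpha)+1}$.
\end{proof}

\section{Copies of $C_\alpha$ in complemented subspaces}\label{positive}

The purpose of this section is to prove the following.

\begin{theorem}\label{gain}
Let $\beta<\omega_1$ and $\gamma=1+\beta$. If a complemented subspace $X$ of $C[0,1]$ contains no copy of $C_{\gamma+1}$, then $Sz(X)\le\omega^{\omega^\beta+1}$.
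\end{theorem}

Fix such an $X\neq\{0\}$. Rosenthal \cite{R1} proved that a complemented subspace of $C[0,1]$ with non-separable dual is isomorphic to $C[0,1]$, so $X^*$ is separable. By Milutin's theorem, we may assume $X$ is the range of a projection $P$ on $C(\Delta)$, where $\Delta=\{0,1\}^\nn$. Put
$$\lambda=\|P\|,\qquad W=P^*B_{C(\Delta)^*},\qquad p_k=P^*\delta_k\in W\quad(k\in\Delta).$$
The set $W$ is weak$^*$-compact and norm separable, $Sz(W)=Sz(X)$, and $P^*\mu=\mu$ for $\mu\in W$. Fix a probability measure $\nu$ on $\Delta$ with respect to which every member of $W$ is absolutely continuous.

Let $\mathcal F_n$ be the algebra of sets depending on the first $n$ coordinates. Let $|\mu|_n$ be the variation of the restriction of $\mu$ to $\mathcal F_n$, and put $\|\mu\|_n=|\mu|_n(\Delta)$. For $A\in\mathcal F_m$ and $n\ge m$, the number $|\mu|_n(A)$ is weak$^*$-continuous in $\mu$ and increases to $|\mu|(A)$ as $n\to\infty$. Applying this to the complement of $A$ gives
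\begin{equation}\label{stable}
|\mu|_n(A)\le|\mu|_m(A)+\|\mu\|_n-\|\mu\|_m.
\end{equation}

\subsection{A derivation}
Let $c=1/4$ and $W_a=\{\mu\in W:\|\mu\|\le a\}$. For clopen $A\subset\Delta$, define $D_a^\eta(A)\subset W_a$ by recursion on $\eta$. A measure $\mu\in W_a$ belongs to $D^\eta_a(A)$ if, for all $\eta'<\eta$, all $\theta>0$ and all weak$^*$-neighborhoods $O$ of $\mu$, there exist a clopen set $B\subset A$ and a measure $\mu'\in O\cap D_a^{\eta'}(B)$ with
$$\nu(B)<\theta,\qquad|\mu'|(B)\ge c.$$
These sets are weak$^*$-compact, increase with $A$, and decrease with $\eta$. At a limit ordinal, $D_a^\eta(A)$ is the intersection of the preceding sets. We write $D^\eta(A)=D^\eta_\lambda(A)$.

\begin{proposition}\label{wolfe}
Let $\xi=\omega^{\gamma+1}$. Then $D^\xi(\Delta)=\varnothing$.
\end{proposition}

\begin{proof}
We suppose otherwise and embed $C_0(L_\xi)$ into $X$, which is a contradiction. Let $\tau=1/20$. Choose $a$ such that $D^\xi_a(\Delta)\ne\varnothing=D^\xi_{a-\tau}(\Delta)$. By compactness, $D_{a-\tau}^{\xi_0}(\Delta)=\varnothing$ for some $\xi_0<\xi$.

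\emph{Step 1: measures of almost maximal norm.} We claim that for all $\xi'<\xi$ and $\theta>0$ there is a pair $(\mu,B)$ with
\begin{equation}\label{pair}
\nu(B)<\theta,\qquad|\mu|(B)\ge c,\qquad\mu\in D_a^{\xi'}(B)
\end{equation}
and $\|\mu\|>a-\tau$. If not, induction on $\eta$ shows that every pair satisfying \eqref{pair} and $\mu\in D_a^{\xi'+\eta}(B)$ has $\mu\in D^\eta_{a-\tau}(B)$. Since $\xi'+\xi_0<\xi$, such a pair exists for $\eta=\xi_0$. This contradicts the choice of $\xi_0$.

We may therefore choose $\xi_j\uparrow\xi$, clopen sets $H_j$ with $\nu(H_j)\to0$, and $\sigma_j\in D_a^{\xi_j}(H_j)$ with $|\sigma_j|(H_j)\ge c$ and $\|\sigma_j\|>a-\tau$. Passing to a subsequence, assume $\sigma_j\to\mu_\varnothing\in W$ and $|\sigma_j|\to\kappa$ in the weak$^*$ topology.

\emph{Step 2: disjointification.} Choose a compact $\nu$-null set $Z$ outside of which the $\nu$-singular part of $\kappa$ has mass less than $\tau/4$. After passing to a subsequence, the absolutely continuous part of $\kappa$ gives $\bigcup_jH_j$ mass less than $\tau/4$. Choose clopen sets $U_j\supset Z$ with $|\sigma_j|(U_j)<\tau/2$, and put $O_j=H_j\setminus U_j$. Then $\kappa(\bigcup_jO_j)<\tau/2$. As the $O_j$ are clopen, a further subsequence satisfies $|\sigma_j|(\bigcup_{i<j}O_i)<\tau/2$.

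Let $Z_j=U_j\cup\bigcup_{i<j}O_i$. Then $|\sigma_j|(Z_j)<\tau$, and the sets $H_j\setminus Z_j$ are pairwise disjoint. Choose a continuous $\pm1$-valued function whose $\sigma_j$-integral exceeds $a-\tau$, and redefine it to be $0$ on $Z_j$. The resulting continuous function $g_j$ satisfies $\sigma_j(g_j)>a-2\tau$.

\emph{Step 3: the tree.} Fix $\ee_s>0$, $s\in\nn$, with $8\sum_ss\ee_s\le1/(400\lambda)$. Following the enumeration of $\Gamma_\xi$, we choose measures $\mu_s$, clopen sets $B_s$ and continuous $\{0,\pm1\}$-valued functions $h_s$ such that, with $f_s=h_s1_{B_s}$,
\begin{enumerate}[(a)]
\item $\mu_s\in D_a^{\rho(s)}(B_s)$, $|\mu_s|(B_s)\ge c$, and $\mu_s(h_s)>a-2\tau$;
\item $|(\mu_s-\mu_{s^-})(f_t)|\le\ee_s$ for all $t<s$;
\item $|\mu_t|(B_s)\le\ee_s$ for all $t<s$ and for $t=\varnothing$.
\end{enumerate}
If $s^-=\varnothing$, take $(\mu_s,B_s,h_s)=(\sigma_j,H_j,g_j)$ for a sufficiently large, unused $j$.

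If $s^-=t\neq\varnothing$, let $h_s$ be $h_t$ redefined to be $0$ on the sets $B_u$ with $u^-=t$ and $u<s$. In addition to (a)--(c), we require of every immediate successor $u$ of $t$ that
$$|\mu_t|(B_u)\le2^{-u}\bigl(\mu_t(h_t)-a+2\tau\bigr).$$
This ensures that $\mu_t(h_s)>a-2\tau$. Since $\mu_t\in D_a^{\rho(t)}(B_t)$ and $\rho(s)<\rho(t)$, we can choose $\mu_s$ arbitrarily weak$^*$-close to $\mu_t$, together with $B_s\subset B_t$ of arbitrarily small $\nu$-measure, so that all the requirements hold.

Functions $f_s$ at nodes with the same immediate predecessor have disjoint supports. If $s^-\ne\varnothing$, then $f_s=f_{s^-}$ on the support of $f_s$. Hence $Ve_s=f_s$ defines an operator $V:C_0(L_\xi)\to C(\Delta)$ of norm at most $1$.

\emph{Step 4: the lower estimate.} By (a),
$$\mu_s(f_s)\ge|\mu_s|(B_s)-\bigl(\|\mu_s\|-\mu_s(h_s)\bigr)\ge c-2\tau.$$
So by (c), $d_s:=(\mu_s-\mu_{s^-})(f_s)\ge1/8$. By (b) and (c), $|(\mu_u-\mu_{u^-})(f_t)|\le2\ee_{\max\{u,t\}}$ for $u\ne t$.

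Let $x=\sum a_te_t$ be a finite sum and put $y=\sum d_ta_te_t$. Summing over $u\preceq s$ and using $|a_t|\le2\|x\|$, we get
\begin{equation}\label{matrix}
|(\mu_s-\mu_\varnothing)(Vx)-y([s])|\le\frac{\|x\|}{400\lambda}\qquad(s\in\Gamma_\xi).
\end{equation}
In particular, $\|y\|\le3\lambda\|x\|$. Applying this to $x=\sum_{i<k}\pm(e_{t_i}-e_{t_{i+1}})$ for a chain $t_1\prec\ldots\prec t_k$ shows that $(d_t)$ has variation at most $3\lambda$ along every chain. So $(1/d_t)$ is bounded by $8$ and has variation at most $192\lambda$ along every chain. Summation by parts now gives $\|x\|\le200\lambda\|y\|$ for every $x$. By \eqref{matrix}, and since $P^*$ fixes $\mu_s-\mu_\varnothing$,
$$\frac{\|x\|}{400\lambda}\le\sup_s|(\mu_s-\mu_\varnothing)(PVx)|\le2\lambda\|PVx\|.$$
Thus $PV$ is an isomorphic embedding into $X$.
\end{proof}

By compactness, we may now fix $w\in\nn$ with $D^{\omega^\gamma w}(\Delta)=\varnothing$.

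\subsection{Strings}
A \emph{string} is a sequence $F=((m_i,n_i))_{i=1}^r$ with $m_1<n_1<m_2<\ldots<n_r$ in $\nn$. It is \emph{on} $M\subset\nn$ if all these integers belong to $M$. It is \emph{$\eta$-large} if $\{m_1,\ldots,m_r\}$ is $\eta$-large, and \emph{long} if $\{m_1,\ldots,m_r\}$ contains $w$ successive $\gamma$-large sets. A \emph{marking} of $F$ is a choice of sets
$$A_i\in\mathcal F_{n_i}\quad\text{with}\quad\nu(A_i)\le2^{-m_i}-2^{-n_i}.$$
For $\mu\in W$, let
$$\Lambda(\mu,F)=\max|\mu|_{n_r}(A_1\cap\ldots\cap A_r),\qquad d(\mu,F)=\|\mu\|_{n_r}-\|\mu\|_{m_1},$$
where the maximum is over all markings. The sum of $d(\mu,F)$ over successive strings $F$ is at most $\lambda$.

Call $\delta>0$ a \emph{bound} if there are an infinite set $M\subset\nn$ and a number $N$ with the following property: for each $\mu\in W$, among any successive long strings on $M$, at most $N$ satisfy $\Lambda(\mu,F)>\delta$.

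\begin{lemma}\label{half}
The number $1/2$ is a bound.
\end{lemma}

\begin{proof}
For a marked string $\Phi$, possibly empty, put $A(\Phi)=\bigcap_iA_i$, with $A(\varnothing)=\Delta$, and
$$W(\Phi)=\{\mu\in W:|\mu|_{n_j}(A_1\cap\ldots\cap A_j)\ge c\text{ for all }j\le r\}.$$
Call $\Phi$ \emph{live} if this compact set is non-empty. Initial segments of live strings are live. For live $\Phi$, let $h(\Phi)$ be the largest $\eta$ such that $W(\Phi)$ meets $D^\eta(A(\Phi))$. This exists by compactness, and $h(\Phi)<\omega^\gamma w$.

Every live one-step extension $\Phi'$ of $\Phi$ whose new pair starts sufficiently late has $h(\Phi')<h(\Phi)$. Otherwise there are such extensions $\Phi_j$ with $\nu(A(\Phi_j))\to0$, and measures $\mu_j\in W(\Phi_j)\cap D^{h(\Phi)}(A(\Phi_j))$. A weak$^*$-cluster point of $(\mu_j)$ would then lie in $W(\Phi)\cap D^{h(\Phi)+1}(A(\Phi))$, which is impossible.

Given a function $\phi$, say an extension $\Phi'$ of $\Phi$ is \emph{$\phi$-late} if each new pair $(m_i,n_i)$ satisfies $m_i\ge\phi(n_{i-1})$, where $n_0=0$. We claim that for each countable $\eta$ there is a function $\phi_\eta$ such that
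\begin{equation}\label{drop}
h(\Phi)\ge h(\Phi')+\omega^\eta
\end{equation}
whenever $\Phi'$ is a live, $\phi_\eta$-late extension of $\Phi$ by an $\eta$-large string. Only finitely many marked strings end at or before a given integer, so the case $\eta=0$ follows from the previous paragraph.

Let $\eta>0$. For live $\Phi$, write $h(\Phi)=\omega^\eta q+z$ with $z<\omega^\eta$, and choose $j=j(\Phi)$ with $z<\omega^{\eta_j}j$. Let $\phi_\eta(n)$ be the maximum of the numbers $j(\Phi)$ and $\phi_{\eta_{j(\Phi)}}(n)$ over all live $\Phi$ ending at or before $n$. Now let $\Phi'$ be as in the claim, and put $j=j(\Phi)$. The added string starts at or after $j$, so it splits into $j$ consecutive $\eta_j$-large strings. Each of them is $\phi_{\eta_j}$-late. By induction, $h(\Phi)\ge h(\Phi')+\omega^{\eta_j}j$. This forces $h(\Phi')<\omega^\eta q$, and \eqref{drop} follows.

Choose $M$ so sparse that every string on $M$ is $\phi_\gamma$-late. A long string splits into $w$ consecutive $\gamma$-large strings. If a marked long string on $M$ were live, \eqref{drop} would give $h(\varnothing)\ge\omega^\gamma w$. So none is live.

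On the other hand, if $\Lambda(\mu,F)>1/2$ and $d(\mu,F)\le1/4$, then by \eqref{stable} a marking attaining $\Lambda(\mu,F)$ is live. Hence every long string $F$ on $M$ with $\Lambda(\mu,F)>1/2$ has $d(\mu,F)>1/4$. We may take $N=4\lambda$.
\end{proof}

\begin{lemma}\label{square}
If $\delta$ is a bound, then so is every $\delta'>\delta^2$. Consequently every positive number is a bound.
\end{lemma}

\begin{proof}
Let $M$ and $N$ witness that $\delta$ is a bound, and fix $\tau>0$ with $\delta^2+4\lambda\tau<\delta'$. By dominated convergence, $\int|p_k|(A)\,d\nu(k)\to0$ as $\nu(A)\to0$ through clopen sets. Also, $k\mapsto p_k|_{\mathcal F_m}$ is norm continuous for each $m$. We may therefore choose an infinite set $M'\subset M$, and for each $m\in M'$ elements $m^-<m<m^+$ of $M$, so that the intervals $[m^-,m^+]$ are disjoint and
\begin{enumerate}[(a)]
\item $\int|p_k|(A)\,d\nu(k)\le\tau2^{-m^--1}$ whenever $A$ is clopen and $\nu(A)\le2^{-m}$;
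\item $\|p_k-p_{k'}\|_m\le\tau$ whenever $k$ and $k'$ agree in the first $m^+$ coordinates.
\end{enumerate}
For a long string $F=((m_i,n_i))_{i=1}^r$ on $M'$, put $F^*=((m_i^-,n_i^+))_{i=1}^r$. This is a long string on $M$, and successive strings $F$ give successive strings $F^*$.

Fix $\mu\in W$ and a marking $(A_i)$ of $F$ attaining $\Lambda(\mu,F)$. Choose an $\mathcal F_{n_r}$-measurable function $f$ with $|f|=1_{A_1\cap\ldots\cap A_r}$ and $\mu(f)=\Lambda(\mu,F)$. Let $B_i$ be the union of those atoms of $\mathcal F_{n_i^+}$ which contain a point $k$ with $|p_k|_{n_i}(A_i)>2\tau$. By (b), $|p_k|(A_i)>\tau$ throughout $B_i$. By (a), $\nu(B_i)\le2^{-m_i^--1}$. So $(B_i)$ is a marking of $F^*$. Put $B=\bigcap_iB_i$.

For all $k$ we have $|Pf(k)|=|p_k(f)|\le\Lambda(p_k,F)\le\lambda$. If $k\notin B_i$ for some $i$, then \eqref{stable} gives
$$|Pf(k)|\le|p_k|_{n_r}(A_i)\le2\tau+d(p_k,F).$$
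By (b), there is an $\mathcal F_{n_r^+}$-measurable function $g$ with $\|g-Pf\|\le\tau$. The function $e_F=\max\{|g|-\delta1_B,0\}$ is also $\mathcal F_{n_r^+}$-measurable, and
\begin{equation}\label{error}
e_F(k)\le3\tau+d(p_k,F)+\lambda1_{\{\Lambda(p_k,F)>\delta\}}.
\end{equation}
Since $\mu(f)=\mu(Pf)$,
\begin{equation}\label{recursion}
\Lambda(\mu,F)\le\lambda\tau+\int|g|\,d|\mu|_{n_r^+}\le\lambda\tau+\delta\Lambda(\mu,F^*)+\int e_F\,d|\mu|.
\end{equation}

Now let $F_1,\ldots,F_q$ be successive long strings on $M'$. We use the bound $\delta$ twice. Applied to $\mu$ and the strings $F_b^*$, it gives $\sum_b\Lambda(\mu,F_b^*)\le q\delta+N\lambda$. Applied to each $p_k$ and the strings $F_b$, together with \eqref{error}, it gives $\sum_be_{F_b}\le3q\tau+\lambda(N+1)$ pointwise. Summing \eqref{recursion}, we obtain
$$\sum_{b=1}^q\Lambda(\mu,F_b)\le q(\delta^2+4\lambda\tau)+\delta N\lambda+\lambda^2(N+1).$$
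If every term on the left exceeds $\delta'$, then $q$ is at most a constant independent of $\mu$ and the strings. So $\delta'$ is a bound. The last assertion follows by iteration from Lemma \ref{half}.
\end{proof}

\subsection{The Szlenk index}

\begin{lemma}\label{move}
Let $\ee>0$ and $u=\ee/5\lambda$. Suppose $\eta'<\eta$, $\mu\in s_\ee^\eta(W)$, $O$ is a weak$^*$-neighborhood of $\mu$, and $\theta>0$. Then there are $\mu'\in O\cap s_\ee^{\eta'}(W)$ and a clopen set $A$ with $\nu(A)<\theta$ and $|\mu'|(A)>u$.
\end{lemma}

\begin{proof}
Choose $\mu_j\in s_\ee^{\eta'}(W)$ converging weak$^*$ to $\mu$, with $\|\mu_j-\mu\|>\ee/2$. The map $k\mapsto p_k$ is Borel for the norm topology, because $W$ is norm separable and each function $k\mapsto\|p_k-\sigma\|$ is lower semicontinuous. By Lusin's theorem, it is norm continuous on a compact set $H$ with $\nu(\Delta\setminus H)<\theta$. The measures $P^*(\mu_j|_H)$ then lie in a norm compact set.

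Suppose $|\mu_j|(\Delta\setminus H)\le u$ for infinitely many $j$. Along a subsequence of these, $P^*(\mu_j|_H)$ converges in norm to some $\sigma$. As $\mu_j=P^*\mu_j$, we have $\limsup\|\mu_j-\sigma\|\le\lambda u$ along this subsequence, and hence $\|\mu-\sigma\|\le\lambda u$. This gives $\ee/2\le2\lambda u$, which is false. So we may take $\mu'=\mu_j$ for a large $j$, and a suitable clopen subset $A$ of the open set $\Delta\setminus H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gain}]
Fix $\ee>0$ and put $u=\ee/5\lambda$. Choose an integer $q\ge\max\{w,4w\lambda/u\}$ and a number $0<\delta<\frac u4\binom qw^{-1}$. By Lemma \ref{square}, $\delta$ is a bound, witnessed by some $M$ and some integer $N$. Let $\mathcal G$ be the concatenation of $q(N+1)$ copies of the class $\mathcal G(\gamma,u/2)$ from Lemma \ref{merge}. Then
$$\dur\mathcal G\le\xi_1:=\omega^{\omega^\beta}q(N+1)<\omega^{\omega^\beta+1}.$$
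It suffices to show that $s_\ee^{\xi_1}(W)=\varnothing$. Suppose instead that $\mu_0\in s_\ee^{\xi_1}(W)$.

We recursively choose a marked string on $M$, together with measures $\mu_i$. At stage $i$, choose $m_i\in M$ beyond $n_{i-1}$, and let $\eta_i$ be the rank of $\{m_1,\ldots,m_i\}$ in the tree defining $\dur\mathcal G$. These ranks are less than $\xi_1$ and strictly decrease. By Lemma \ref{move}, choose $\mu_i\in s_\ee^{\eta_i}(W)$ and a clopen set $A_i$ with $\nu(A_i)<2^{-m_i-1}$ and $|\mu_i|(A_i)>u$. We take $\mu_i$ so weak$^*$-close to $\mu_{i-1}$ that the inequalities $|\mu_i|_{n_j}(A_j)>u$, $j<i$, persist. Then choose $n_i>m_i$ in $M$ with $A_i\in\mathcal F_{n_i}$ and $|\mu_i|_{n_i}(A_i)>u$. The process stops when $\{m_1,\ldots,m_r\}\in\mathcal G$. The measure $\mu=\mu_r$ satisfies $|\mu|_{n_i}(A_i)>u$ for all $i\le r$.

Our string splits into $N+1$ successive groups. The left endpoints in each group form $q$ successive members $E_1,\ldots,E_q$ of $\mathcal G(\gamma,u/2)$. Fix one group, let $n$ be its last right endpoint, and put $\pi=|\mu|_n$. Attach $A_i$ to the integer $m_i$. Lemma \ref{merge} gives $\gamma$-large sets $F_b\subset E_b$ with $\pi(A^{F_b})\ge u/2$ for $b\le q$. The set of points lying in at least $w$ of the sets $A^{F_b}$ has measure at least $u/2-w\lambda/q\ge u/4$. Hence some $w$ of these sets have an intersection of measure greater than $\delta$.

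Consecutive pairs $(m_i,n_i),\ldots,(m_j,n_j)$ may be merged into the pair $(m_i,n_j)$, marked by $A_i\cup\ldots\cup A_j$. Thus each $A^{F_b}$ is the intersection of a marking of a string on $M$ whose set of left endpoints is $F_b$. Concatenate the $w$ selected strings, and increase the last right endpoint to $n$. The result is a long string $F$ on $M$, lying within the group, with $\Lambda(\mu,F)>\delta$. Doing this in all $N+1$ groups contradicts the choice of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(i)]
If $\alpha$ is a power of $\omega$, then $\cc(\alpha)=\bb(\alpha)$, and we apply Bourgain's theorem to a projection onto $X$. Otherwise $\omega^\beta<\alpha<\omega^{\beta+1}$ for some $\beta$. Then $\cc(\alpha)=1+\beta+1$ and $Sz(X)>\omega^\alpha\ge\omega^{\omega^\beta+1}$, so Theorem \ref{gain} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Both $\bb(\alpha)$ and $\cc(\alpha)$ are at most $\alpha$. For finite $\alpha$, we have $\bb(\alpha)=\alpha$ exactly when $\alpha=1$, and $\cc(\alpha)=\alpha$ exactly when $\alpha\in\{1,2\}$. For infinite $\alpha$, the equality $\bb(\alpha)=\alpha$ means that $\omega^\alpha=\alpha$. The equality $\cc(\alpha)=\alpha$ means that $\omega^\beta<\alpha$ for all $\beta<\alpha$, that is, $\alpha$ is an epsilon number or the successor of one.

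The assertion about surjections now follows from Bourgain's theorem and Theorem \ref{A}. Theorem \ref{B}(i) gives (iii)$\Rightarrow$(i), and Theorem \ref{B}(ii) gives (ii)$\Rightarrow$(iii). Finally, assume (i), and let $X$ be complemented in $C_\alpha$ with $Sz(X)=\omega^{\alpha+1}$. Since $C_\alpha$ is isomorphic to a complemented subspace of $C[0,1]$, the space $X$ contains $C_\alpha$. By \cite[Theorem 1]{P}, a separable space containing $C_\alpha$ contains a complemented copy of it. As $C_\alpha$ is isomorphic to $c_0(C_\alpha)$, Pe\l czy\'nski's decomposition method shows that $X$ is isomorphic to $C_\alpha$.
\end{proof}

\end{document}
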